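# Hurwitz Generating Series of Elliptic Curves in Odd Characteristic as Configuration Space Integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the simply branched covers of an elliptic curve in odd characteristic $p$, with general branch points, in every genus $g\ge2$ and every degree. The count depends only on whether the curve is ordinary or supersingular. In both cases the generating series is given by explicit configuration space integrals and is a quasi-modular form of weight $6g-6$, of level $p$ and $p^2$ respectively. The Fricke involution leads from the ordinary series to the supersingular one.

## 1 Introduction

Covers of a complex elliptic curve are counted by quasi-modular forms, and these forms are integrals over configuration spaces of a second elliptic curve. This paper solves the same counting problem in odd characteristic.

### 1.1 Review on Hurwitz generating series of elliptic curves

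Let $E$ be an elliptic curve over an algebraically closed field $k$ of characteristic different from $2$. Fix $g\ge2$, put $b=2g-2$, and take general points $t_1,\dots,t_b\in E$. Let $N_{g,d}(E)$ be the number of connected separable covers $f:C\to E$ of degree $d$ with one simple ramification point over each $t_i$ and no other ramification. Each cover has weight $1/|\mathrm{Aut}f|$.

Let $\mathcal G_g$ be the set of connected trivalent multigraphs without loops on the vertex set $\{1,\dots,b\}$. Orient each edge as $e:i\to j$ with $i<j$, and let $\mathrm{Aut}\,\Gamma$ be the group of permutations of parallel edges. In characteristic zero,
$$\sum_d N_{g,d}(E)q^d=F_g^{\mathbb C}(q):=\sum_{\Gamma\in\mathcal G_g}\frac1{|\mathrm{Aut}\,\Gamma|}[v^0]\prod_{e:i\to j}P_0(v_j/v_i),\qquad P_0(u)=\sum_{n\ne0}\frac{nu^n}{1-q^n}.\tag{1.1}$$
Here $[v^0]$ is the constant term in the region $|v_1|>\dots>|v_b|>|qv_1|$. It is an ordered $A$-cycle integral on the configuration space of $\mathbb C^*/q^{\mathbb Z}$.

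Formula (1.1) is Dijkgraaf's mirror theorem [Dij95, BBBM17], and $F_g^{\mathbb C}$ is quasi-modular of weight $6g-6$ [KZ95]. The quasi-modularity extends to all stationary Gromov–Witten series [BO00, OP06], which Zhou [Zho23] expressed as configuration space integrals of Szegő kernels.

In characteristic $p$, formula (1.1) holds for $d<p$ and fails beyond that range, because covers can reduce to inseparable maps. Hurwitz numbers with $d\ge p$ have been computed for special families of covers of $\mathbb P^1$ with few branch points, for example in [BW04, BO11]. To our knowledge, no formula valid in all degrees was known for a target of positive genus. Moreover, the tame fundamental group varies with the curve [Tam04], so it is not clear in advance how $N_{g,d}(E)$ depends on $E$.

### 1.2 Configuration space integrals in characteristic $p$

From now on $k$ has odd characteristic $p$. Put $\zeta=e^{2\pi i/p}$ and
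$$P(u)=\sum_{p\nmid n}\frac{nu^n}{1-q^n},\qquad P_a(u)=\sum_{n\neq0}\frac{nu^n}{1-\zeta^aq^n}\quad(a\in\mathbb F_p).$$
For $a\ne0$ one has $P_a(e^z)=-\partial_zS(z,2\pi ia/p)$, where $S$ is the Szegő kernel of [Zho23]. A *flow* on $\Gamma$ is a function on the edges for which inflow equals outflow at each vertex. Define
$$F_g=\sum_{\Gamma\in\mathcal G_g}\frac{1}{|\mathrm{Aut}\,\Gamma|}[v^0]\prod_{e:i\to j}P(v_j/v_i),\qquad F_g^*=\sum_{\Gamma\in\mathcal G_g}\frac1{|\mathrm{Aut}\,\Gamma|}\sum_\phi[v^0]\prod_{e:i\to j}P_{\phi_e}(v_j/v_i),$$
where $\phi$ runs over the nowhere-zero $\mathbb F_p$-valued flows on $\Gamma$.

**Theorem 1.1** (= Theorem 4.2). *For every ordinary elliptic curve $E$ over $k$ and every $g\ge2$,*
$$\sum_{d\ge1}N_{g,d}(E)\,q^d=F_g(q).$$

**Theorem 1.2** (= Theorem 4.5). *Put $T_{g,n}=[q^{pn}]F_g+p^{3g-4}[q^n]F_g^*$ for integers $n\geq1$, and $T_{g,n}=0$ otherwise. For every supersingular elliptic curve $E$ over $k$,*
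$$N_{g,d}(E)=\begin{cases}[q^d]F_g,&p\nmid d,\\[2pt] T_{g,d/p}-p^{3g-5}\,T_{g,d/p^2},&p\mid d.\end{cases}$$

**Theorem 1.3** (= Theorem 5.1). *The series $F_g$ is a quasi-modular form of pure weight $6g-6$ for $\Gamma_0(p)$, and $F_g^*$ is its Fricke transform. The series $T_g=\sum T_{g,n}q^n$ is quasi-modular for $\mathrm{SL}_2(\mathbb Z)$. The supersingular generating series*
$$F_g(q)+p^{3g-4}F_g^*(q^p)-p^{3g-5}\,T_g(q^{p^2})$$
*is quasi-modular of pure weight $6g-6$ for $\Gamma_0(p^2)$.*

The proof attaches to each cover the line spanned by $f^*dz$. When the cover becomes inseparable, this line survives and is spanned by an exact differential. On the Tate curve, a maximum principle rules out exact limits and leaves a sum over graphs. On an arbitrary curve, a bound for $a$-numbers in Hurwitz spaces shows that exact limits occur only when $E$ is supersingular and the source stays smooth. We compute their multiplicities by crystalline deformation theory, and we count them by deforming the exact differential to a logarithmic one.

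Exact differentials on inseparable components are a known tool; see [CTT16, BT20, Hip26]. The $p$-rank strata of double covers of a fixed elliptic curve are studied in [CDG+25]. The averaging argument behind Theorem 1.3 adapts [OP18, Appendix A] and [LZ21] to higher level.

### Structure of the paper

Section 2 constructs two moduli spaces and counts their points over the Tate curve. Section 3 contains the dimension estimates. Section 4 specializes to an arbitrary elliptic curve and proves Theorems 1.1 and 1.2. Section 5 proves Theorem 1.3, using a lemma on elliptic functions from Appendix A.

### Notation and conventions

- The degree of a zero-dimensional stack counts each point with the length of its local ring, divided by its number of automorphisms.
- Points of $E$ over an extension of $k$ are *independent* if they form a generic point of a power of $E$.
- For a family of smooth curves, $\mathbb H=H^1_{\rm dR}$, with Hodge bundle $\mathbb E$ and Gauss–Manin connection $\nabla$. Frobenius and Verschiebung are horizontal linear maps $\mathsf F:\mathbb H^{(p)}\to\mathbb H$ and $\mathsf V:\mathbb H\to\mathbb H^{(p)}$. They satisfy $\langle\mathsf Fx,y\rangle=\langle x,\mathsf Vy\rangle$ and $\ker\mathsf F=\operatorname{im}\mathsf V=\mathbb E^{(p)}$. The subbundle $\operatorname{im}\mathsf F=\ker\mathsf V$ is Lagrangian.
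- On differentials, $\mathsf V$ is the Cartier operator:
$$\mathsf V(\varphi\,dx)=-(\partial_x^{p-1}\varphi)(dx)^{(p)},\qquad(\varphi\,dx)^{(p)}=\varphi^p(dx)^{(p)}.\tag{1.2}$$
A form $\eta$ is *exact* if $\mathsf V\eta=0$ and *logarithmic* if $\mathsf V\eta=\eta^{(p)}$.
- We write $dz$ for an invariant differential on $E$, and $\mathsf V\,dz=\mathrm{Ha}\cdot dz^{(p)}$. We choose $e_1\in H^1_{\rm dR}(E)$ with $\langle e_1,dz\rangle=1$. For a fixed supersingular curve we scale $dz$ so that $\mathsf Fe_1^{(p)}=dz$; then $\mathsf Ve_1=-dz^{(p)}$.
- A nonconstant map to $E$ factors as $\mathrm{Fr}^m\circ\pi$, where $\pi$ is a separable map to a Frobenius twist of $E$.
- The ideal $I^{[p]}$ is generated by the $p$-th powers of the elements of $I$.

## 2 Construction of the moduli spaces

### 2.1 Definitions

Let $\mathcal P$ be the stack of smooth genus $g$ curves $C$ with distinct points $y_1,\dots,y_b$ whose sum is the divisor of a regular differential $\eta$. It is étale over the projectivized Hodge bundle, hence smooth of dimension $4g-4$. The form $\eta$ is determined up to scale, and we choose it locally.

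**Definition 2.1.** Given $(E,t_1,\dots,t_b)$, consider the points of $\mathcal P$ together with a map $f:C\to E$ of degree $d$ such that $f(y_i)=t_i$. The map may be inseparable.

- The stack $\mathcal M_d$ parametrizes such data with a scalar $c$ satisfying $f^*dz=c\eta$ and $\mathsf V\eta=\mathrm{Ha}\cdot c^{p-1}\eta^{(p)}$.
- The stack $\mathcal L_d$ parametrizes such data with a scalar $\epsilon$ satisfying $\mathsf V\eta=\epsilon\,\eta^{(p)}$.

Where $c\neq0$, the second equation of $\mathcal M_d$ follows from the first. This open part is the Hurwitz stack of simply branched covers, which is étale over the base [Ful69]. When $\mathcal L_d$ is zero-dimensional, we split it as $\mathcal L_d^0\sqcup\mathcal L_d^1$ according to whether the trace $f_*\eta$ is zero or nonzero.

### 2.2 Reduction of differentials

Let $(C,y,\eta)$ be a point of $\mathcal P$ over a complete valued field with algebraically closed residue field, and suppose that $(C,y)$ has stable reduction. Let $X_v$ be the normalized components of the reduction. Say that $X_v$ has genus $\gamma_v$, carries $n_v$ marked points, and has $s_v$ branches of nodes.

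**Lemma 2.2.** *Suppose that the reduction is singular and that $\eta$ is exact or logarithmic. Then one of the following holds.*

*(a) Some $X_v$ with $n_v\ge2$ carries an exact form which has a pole, and whose zeros are simple and are the marked points.*

*(b) The form $\eta$ is logarithmic. It reduces on every $X_v$ to a logarithmic form with simple poles at all branches of nodes and simple zeros at the marked points. In particular $n_v=2\gamma_v-2+s_v\ge1$.*

*Proof.* Let $\ell_v$ be the valuation of $\eta$ along $X_v$, as a section of the dualizing sheaf, and let $\eta_v$ be its leading coefficient. Away from the nodes, the divisor of $\eta_v$ is the sum of the marked points.

At a node $xy=\varpi$ joining $v$ to $v'$, the form $\eta$ is a constant times a unit times $x^n\,dx/x$. Thus $\eta_v$ has order $n-1$ there, and $\ell_{v'}-\ell_v=n\cdot\mathrm{val}(\varpi)$.

If $\eta$ is exact, so is every $\eta_v$. If $\eta=\varphi\,dx$ is logarithmic, then $-\partial_x^{p-1}\varphi=\varphi^p$. This forces $\ell_v\ge0$, with $\eta_v$ logarithmic when $\ell_v=0$ and exact when $\ell_v>0$. If all $\ell_v$ vanish we obtain (b), where $n_v\geq 1$ follows from stability.

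In the remaining cases take $v$ with $\ell_v$ maximal. Then $\eta_v$ is exact and has a pole at every node. An exact form has no simple poles, so $n_v\ge2\gamma_v-2+2s_v$. If $n_v\le1$, then $\gamma_v=0$ and $s_v=1$, which contradicts stability. ∎

### 2.3 Evaluation on the Tate curve

**Proposition 2.3.** *Let $(E,t_1,\dots,t_b)$ be a geometric generic point of the moduli of such data. Then $\mathcal M_d$ and $\mathcal L_d$ are zero-dimensional, and $\eta$ is not exact at any of their points. Moreover*
$$\sum_d\deg\mathcal M_d\;q^d=F_g,\qquad\sum_d\big((p-1)\deg\mathcal L^0_d-\deg\mathcal L^1_d\big)q^d=F_g^*.$$

*Proof.* Take $E=\mathbb G_m/Q^{\mathbb Z}$ over a complete algebraically closed field, with
$$0<\mathrm{val}(t_1)<\dots<\mathrm{val}(t_b)<\mathrm{val}(Q).$$
Choose these valuations linearly independent over $\mathbb Q$. The $j$-invariant and the Tate $X$-coordinates of the $t_i$ then have linearly independent valuations, so the point is generic.

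*The reduction.* On the tube of the smooth locus of a component of the stable reduction, $f$ lifts to an invertible function. Such a function has constant absolute value. So each component carries at most one marked point.

By Lemma 2.2, $\eta$ is not exact, and after scaling it we are in case (b) with all $n_v=1$. The residue theorem excludes $(\gamma_v,s_v)=(1,1)$. Hence the reduction is the graph curve of a trivalent graph $\Gamma$, and the residues of $\eta$ form a nowhere-zero $\mathbb F_p$-flow $\phi$. In particular $\Gamma$ has no loops. We now count triples $(C,f,\eta)$ with $\eta$ logarithmic.

*Uniformization.* Let $k[[s_e]]$ be the universal deformation ring of the graph curve, where $s_e$ smooths the node $e$. We use the Schottky uniformization [MD73, GvdP80].

Each integer flow $w$ gives an invertible function $u_w$ on the universal cover, with constant multipliers under deck transformations. On each component it is a monomial in the $s_e$ times a function whose reduction has orders $\pm w_e$ at the three nodes. The construction works over $k[[s_e]]$: the piecewise linear function with slopes $w$ defines a line bundle of multidegree zero on a tree of projective lines, and $u_w$ trivializes it.

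Every invertible function with constant multipliers is a constant multiple of some $u_w$. This persists over Artinian bases, because $H^1$ of the graph maps isomorphically onto $H^1(C,\mathcal O)$.

The regular logarithmic forms are the $d\log u_w$, and they depend only on $w\bmod p$. They deform uniquely, since $C$ is ordinary. So $\phi$ determines $\eta$. It also determines one simple zero $y_i$ on each component, as a section over $k[[s_e]]$.

*The equations.* For an edge $e:i\to j$ and adjacent lifts of the marked points,
$$u_w(\tilde y_j)/u_w(\tilde y_i)=s_e^{w_e}\upsilon_e(s),\qquad \upsilon_e\in k[[s]]^\times.$$
A multiple of $u_w$ descends to a map with $f(y_i)=t_i$ exactly when there are integers $m_e$ with
$$s_e^{w_e}\upsilon_e(s)=Q^{m_e}t_j/t_i\qquad\text{for all }e:i\to j.\tag{2.1}$$
Comparing valuations, each edge must satisfy either $w_e>0$ and $m_e\ge0$, or $w_e<0$ and $m_e<0$. The map $s\mapsto(s_e^{|w_e|}\upsilon_e^{\pm1})_e$ is a finite flat endomorphism of the formal polydisc, of degree $\prod|w_e|$. So (2.1) then has $\prod|w_e|$ solutions, counted with multiplicity.

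Consider a circle in $E$ of valuation between $\mathrm{val}(t_b)$ and $\mathrm{val}(Q)$. Its preimage consists of $|m_e|$ circles in the annulus of each edge $e$, each of degree $|w_e|$. Adding degrees and residues gives
$$d=\sum_e w_em_e,\qquad f_*\eta=\Big(\sum_e\phi_em_e\Big)\frac{dx}{x}.$$

*Summation.* Summing $|w|\,u^wq^{wm}\zeta^{am}$ over the allowed pairs $(w,m)$ gives $P_a(u)$, and $[v^0]$ imposes the flow condition on $w$.

The points of $\mathcal M_d$ are the triples with $\eta=f^*(dx/x)$, that is, with $\phi\equiv w$. This gives $F_g$.

Let $L_a$ count the triples of degree $d$ with trace $a\,dx/x$. Then $[q^d]F_g^*=\sum_a\zeta^aL_a$. Each point of $\mathcal L_d$ gives $p-1$ logarithmic forms. Therefore $L_0=(p-1)\deg\mathcal L_d^0$, and $L_a=\deg\mathcal L_d^1$ for $a\ne0$. ∎

## 3 Exact differentials on covers of an elliptic curve

Fix any elliptic curve $E$ over $k$. Let $\mathcal S$ be the stack of separable maps $\pi:X\to E$ of a given degree, with $X$ smooth of genus $\gamma$. Put $\omega=\pi^*dz$ and $R=\operatorname{div}\omega=\sum m_r\,r$.

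The normal sheaf of $\pi$ is $\mathcal O_R$. So $\mathcal S$ is smooth of dimension $2\gamma-2$, with tangent space $H^0(\mathcal O_R)$. A tangent vector $\psi$ has Kodaira–Spencer class represented by the local vector fields $\psi/\omega$. Hence, for regular forms $\xi$ and $\xi'$,
$$\langle\nabla_\psi\xi,\xi'\rangle=\pm\sum_r\operatorname{Res}_r\frac{\psi\,\xi\xi'}{\omega}.\tag{3.1}$$

Let $\mathcal A$ be the space of regular exact forms on $X$, let $a=\dim\mathcal A$, and let $\bar{\mathcal A}$ be the image of $\mathcal A$ in $H^0(\Omega_X|_R)$. Only multiples of $\omega$ vanish on $R$. So $\dim\bar{\mathcal A}$ is $a$ if $E$ is ordinary and $a-1$ if $E$ is supersingular.

### 3.1 Dimension estimates

**Lemma 3.1.** *For an irreducible substack $\mathcal T\subset\mathcal S$, one has $\operatorname{codim}\mathcal T\ge\dim\bar{\mathcal A}$ at a general point of $\mathcal T$.*

*Proof.* Work in an étale chart. Shrink $\mathcal T$ so that it is smooth, $\mathcal A$ is a bundle on it, and the multiplicities $m_r$ are constant. We find two kinds of conditions on a vector $\psi$ tangent to $\mathcal T$.

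First fix $r$, with local coordinate $x$, and write $m=m_r=p^im'$ with $p\nmid m'$. Along $\mathcal T$ the Weierstrass polynomial of $\omega$ has a single root, so it has the form $(x^{p^i}-\lambda)^{m'}$. Hence $d\psi$ is a constant multiple of $\omega/x^{p^i}$ modulo $x^m\,dx$. If $i=0$, this multiple is accounted for by $\psi=\omega/dx$, which vanishes on $R$. So the germ of $\psi$ lies in a subspace $\mathcal D_r\subset k[x]/(x^m)$ which contains the constants and satisfies
$$\dim\mathcal D_r\le\lfloor m_r/p\rfloor+1 .$$

Second, $\ker\mathsf V$ is horizontal and isotropic. By (3.1),
$$\sum_r\operatorname{Res}_r(\psi\,\xi^2/\omega)=0\qquad(\xi\in\mathcal A).\tag{3.2}$$

Let $\mathcal J_r$ be the space of exact jets at $r$, spanned by the $x^{i-1}dx$ with $1\le i\le m_r$ and $p\nmid i$. The quadratic form $B_r(\xi)=\operatorname{Res}_r\xi^2/\omega$ is nonzero on $\mathcal J_r$. Indeed, it pairs the indices $1$ and $m_r$ if $p\nmid m_r$, and the indices $2$ and $m_r-1$ if $p\mid m_r$.

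Let $\rho$ be the dimension of the span of the forms $B_r$ on $\bar{\mathcal A}\subset\bigoplus\mathcal J_r$. Testing on locally constant $\psi$ shows that the conditions (3.2) have rank at least $\rho$ on $\bigoplus\mathcal D_r$. Also, the common zero locus of the $B_r$ in $\bar{\mathcal A}$ has codimension at most $\rho$ and lies in a product of quadrics. Therefore
$$\dim\mathcal T\le\sum_r\big(\lfloor m_r/p\rfloor+1\big)-\rho,\qquad\dim\bar{\mathcal A}\le\rho+\sum_r\big(m_r-\lfloor m_r/p\rfloor-1\big).\tag{3.3}$$
The right-hand sides add up to $2\gamma-2$. ∎

**Proposition 3.2.** *Let $\pi:X\to E$ be a separable map over an algebraically closed extension of $k$. Let $\eta\neq0$ be an exact meromorphic form on $X$ whose zeros $y_1,\dots,y_n$ are simple, and suppose that the points $\pi(y_i)$ are independent. Then $E$ is supersingular and $\eta$ is regular.*

*Moreover, let $\mathcal T$ be the closure of $(X,\pi)$ in $\mathcal S$. Then $\operatorname{codim}\mathcal T=a-1$, the line $[\eta]$ is the generic point of $\mathbb P\mathcal A$ over $\mathcal T$, and $(X,\pi,[\eta])$ is algebraic over the field generated by the $\pi(y_i)$.*

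*Proof.* Let $\eta$ have $s$ poles, of orders $l_j+1$, so that $n=2\gamma-2+s+\sum l_j$. Exact forms have no residues. So the exact forms with at most these poles make up a space of dimension at most $a+\sum l_j$. By Lemma 3.1, the transcendence degree of $(X,\pi,[\eta])$ over $k$ is at most
$$(2\gamma-2-\dim\bar{\mathcal A})+s+\Big(a+\sum l_j-1\Big)=n-1+(a-\dim\bar{\mathcal A}).$$
By hypothesis it is at least $n$. So $E$ is supersingular and every estimate is an equality.

Suppose $s\ge1$. By equality the poles are generic, so they avoid $R$. Write $\eta=du$. Away from the poles of $\eta$, the function $u$ is locally a regular function plus a $p$-th power. Since $\omega$ is exact, $u\omega$ has no residue at such points.

The residue theorem for $u\omega$ is therefore a linear condition on the principal parts of $\eta$. It is nontrivial because $\omega$ does not vanish at the poles. This lowers the estimate by one, a contradiction. So $s=0$, and the remaining claims restate the equalities. ∎

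### 3.2 A Hermitian invariant

For a regular exact form $\eta$, choose $\chi\in\mathbb H^{(p)}$ with $\mathsf F\chi=\eta$, and put
$$h(\eta)=\langle\chi,\eta^{(p)}\rangle.$$
The class $\chi$ is unique modulo $\mathbb E^{(p)}$, so $h$ is well defined. By adjointness, $\mathsf V\mathbb E$ is the annihilator of $\mathsf F^{-1}\mathcal A$.

**Proposition 3.3.** *In the situation of Proposition 3.2, $h(\eta)=0$ if and only if $\eta$ is a multiple of $\omega$ and $p\mid\deg\pi$. In that case $a=1$, and there is a regular form $\eta_2$ with*
$$\mathsf V\eta_2=\eta^{(p)},\qquad\langle\chi,\eta_2^{(p)}\rangle\ne0.$$

*Proof.* **The case $a=1$.** Here $\mathcal T$ is open, $R$ is reduced, and we may take $\eta=\omega$. The class $\beta=\pi^*e_1$ is horizontal and $\chi=\beta^{(p)}$. So $h(\omega)=\langle\beta,\omega\rangle^p=\deg\pi$ in $k$.

Suppose this vanishes. Then $\omega^{(p)}\in\mathsf V\mathbb E$, so $\eta_2$ exists. Both $\beta+\eta_2$ and $\nabla\eta_2$ lie in $\ker\mathsf V$, whence
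$$d\langle\beta,\eta_2\rangle=\langle\beta,\nabla\eta_2\rangle=-\langle\eta_2,\nabla\eta_2\rangle.$$
If $\langle\beta,\eta_2\rangle$ vanished identically, (3.1) would make $\eta_2$ vanish on $R$. Then $\eta_2$ would be a multiple of $\omega$, which contradicts $\mathsf V\eta_2\ne0$.

**The case $a\ge2$.** Suppose $h(\eta)=0$; we derive a contradiction. Since $\eta$ is generic in $\mathcal A$, the sesquilinear form underlying $h$ vanishes on $\mathcal A$. Thus $\mathcal A^{(p)}\subset\mathsf V\mathbb E$, and the space
$$\mathcal A_2=\{w\in\mathbb E:\mathsf Vw\in\mathcal A^{(p)}\}$$
has dimension $2a$. In particular $\gamma\ge4$.

The curve $X$ is not hyperelliptic. Otherwise the zeros of $\eta$ would form $\gamma-1$ conjugate pairs with the same sum in $E$, contrary to independence.

We now work at a general point of $\mathcal T$. Both inequalities in (3.3) are equalities, which gives two facts.

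1. The tangent space of $\mathcal T$ is the whole subspace of $\bigoplus\mathcal D_r$ defined by (3.2).
2. For each $r$, the space $\bar{\mathcal A}$ contains an irreducible component $\mathcal Q_r$ of the quadric $\{B_r=0\}\subset\mathcal J_r$.

*Step 1: a base point $r$ of $\mathcal A$ has $m_r=1$.* At a base point, $\mathcal Q_r$ must be the hyperplane of jets vanishing at $r$. Suppose $m=m_r\ge2$. If $p\nmid m$, then $x^{m-1}dx\in\mathcal Q_r$ gives a function $\xi/\omega$ of degree one on $X$, which is impossible. If $p\mid m$, then $x\,dx$ and $x^{m-2}dx$ lie in $\mathcal Q_r$ and pair nontrivially, which is also impossible.

*Step 2: each $\xi\in\mathcal A$ has $\xi^{(p)}=\mathsf Vw$ for a regular form $w$ vanishing on $R'$, where $R'$ is $R$ with the base points removed.* If $\mathsf Vw=\xi^{(p)}$, then $\nabla w\in\ker\mathsf V$. By (3.1), the quadratic differentials $\eta w$ with $w\in\mathcal A_2$ are therefore conormal to $\mathcal T$.

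The conormal space has dimension $a-1$. So the subspace $\mathcal W\subset\mathcal A_2$ of forms vanishing on $R'$ has dimension at least $a+1$. By Step 1, $\mathcal W\cap\mathcal A$ is spanned by $\omega$. Hence $\mathsf V\mathcal W=\mathcal A^{(p)}$.

*Step 3: $R$ is reduced.* If $m_r\ge p$, then $\mathsf Vw$ vanishes at $r$ for all $w\in\mathcal W$, by (1.2). This makes $r$ a base point, contrary to Step 1.

If $2\le m_r<p$, then $\mathcal J_r$ consists of all jets and $B_r$ is nondegenerate. So either $m_r=2$ and $\mathcal Q_r$ is a line, or $\mathcal Q_r$ spans $\mathcal J_r$. In both cases some $\xi/\omega$ is nonconstant of degree at most two, which is impossible.

*Step 4: the contradiction.* Now $\rho=\dim\bar{\mathcal A}$, and the $B_r$ are squares of evaluation functionals which span $\bar{\mathcal A}^*$. Since $p$ is odd, each nonzero functional is proportional to a member of one fixed basis. Let $R_1\subset R'$ be one proportionality class. There is $\xi\in\mathcal A$ such that $\lambda=\xi/\omega$ has polar divisor $R_1$. As $X$ is not hyperelliptic, $R_1$ contains three points $r,r',r''$.

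By fact 1 there is, étale locally, a vector field on $\mathcal T$ that moves the branch point under $r$ with unit speed and moves no other branch point except the one under $r'$. Lift it to a derivation $D$ on the family of curves that kills the functions from $E$. Let $\partial_z$ be the vertical derivation dual to $\omega$. Then $D$ commutes with $\partial_z$. It is regular away from $r$ and $r'$, it is tangent to the other ramification sections, and $D+\partial_z$ is regular at $r$.

Take $w=\mu\omega$ as in Step 2. Since $\omega$ is exact, (1.2) reads
$$\partial_z^{p-1}\mu=-\lambda^p.$$
The function $\mu$ is regular on $R_1$, so the form $(D\mu)\omega$ is regular. It is exact because $D(\lambda^p)=0$. It vanishes at $r''$, and hence on all of $R_1$.

Repeating this, every $D^i\mu$ is regular at $r$. Then $\partial_z^{p-1}\mu=\big((D+\partial_z)-D\big)^{p-1}\mu$ is regular at $r$. But $\lambda^p$ has a pole there. ∎

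## 4 Specialization to an arbitrary elliptic curve

Let $\mathcal E$ be the universal curve over an étale neighbourhood of $E$ in $\mathcal M_{1,1}$. Let $\mathcal O=\kappa[[j]]$, with $\kappa$ algebraically closed, dominate the local ring of $\mathcal E^b$ at the generic point of $E^b$. We consider $\mathcal M_d$ and $\mathcal L_d$ over $\mathcal O$. Proposition 2.3 describes their generic fibers.

We use the following form of Grothendieck–Messing theory [Mes72, BBM82]. Let $C$ and $\mathcal E$ be given over a complete local ring $S$ of characteristic $p$, and let $f$ be a map of the closed fibers. Normalize its deformations by $f(y_1)=t_1$. Then $f$ deforms, uniquely, over a maximal quotient $S/I$.

For a proper ideal $J\supset I$, the map $f^*$ on de Rham cohomology lifts canonically from $S/J$ to $S/J^2$. The lift is compatible with composition, with $\mathsf F$ and with $\mathsf V$. Write
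$$\alpha=f^*dz,\qquad\beta=f^*e_1$$
for the lifted classes. Over an intermediate quotient, $f$ deforms if and only if $\alpha\in\mathbb E$, and then the lift is the actual pullback.

### 4.1 Flatness and the ordinary case

**Proposition 4.1.** *The completed local rings of $\mathcal M_d$ and $\mathcal L_d$ at points of the closed fiber are cut out by $4g-3$ equations in a power series ring over $\mathcal O$ in $4g-3$ variables. They are finite and flat over $\mathcal O$. Every point of the generic fiber specializes to the closed fiber. Consequently the two fibers have the same degree.*

*Proof.* *Equations.* The variables are the coordinates of $\mathcal P$ together with $c$ or $\epsilon$. The condition on $\mathsf V\eta$ gives $g$ equations, and the conditions $f(y_i)=t_i$ for $i\geq2$ give $2g-3$.

For $\mathcal L_d$, the ideal $I$ is generated by the $g$ elements $\langle\alpha,\xi\rangle$, with $\xi$ in a basis of $\mathbb E$, by Nakayama's lemma.

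For $\mathcal M_d$, impose the condition on $\mathsf V\eta$, and let $J$ be the ideal where $f$ deforms with $f^*dz=c\eta$. It is generated by the coordinates of $\alpha-c\eta$. Modulo $J^2$,
$$\mathsf V(\alpha-c\eta)=\mathrm{Ha}\cdot(\alpha-c\eta)^{(p)}=0.$$
Since $\ker\mathsf V$ is a direct summand of rank $g$, the ideal $J$ has $g$ generators.

*Finiteness.* The points of the closed fiber with $\eta$ exact are algebraic over $k(t_1,\dots,t_b)$, by Proposition 3.2 applied to the separable part of $f$. So are the other points: $(C,f)$ has at most $b$ moduli, and $C$ has finitely many regular logarithmic forms. The closed fibers are thus finite. The local rings are therefore complete intersections, finite and flat over $\mathcal O$.

*Specialization.* Take a point of the generic fiber, with $\eta$ scaled to be logarithmic. After a finite extension, $(C,y)$ has a stable model. The map $f$ extends to it, because $E$ contains no rational curves. If the reduction is smooth, we rescale $\eta$ and obtain a point over the valuation ring. Suppose it is singular. Case (a) of Lemma 2.2 is excluded by Proposition 3.2, so we are in case (b).

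Let $\kappa_v$ be the algebraic closure of the field generated over $k$ by the $n_v$ points $t_i$ with $y_i\in X_v$. We claim that the branches of nodes on $X_v$ map to points of $E(\kappa_v)\setminus E(k)$.

This is clear if $f$ is constant on $X_v$. Otherwise, the data consisting of $X_v$, the map $f$ and the $s_v$ branches have at most $2\gamma_v-2+s_v=n_v$ moduli, and they determine $\eta_v$ up to finitely many choices. So they have exactly $n_v$ moduli and are defined over $\kappa_v$. The branches are then generic, and their images are independent.

For $v\ne v'$ one has $\kappa_v\cap\kappa_{v'}=k$, so no node joins two different components. The reduction is thus irreducible, and $f$ is nonconstant on it. But then the two branches of a node have independent images, which is absurd. ∎

**Theorem 4.2.** *If $E$ is ordinary, or if $p\nmid d$, then $N_{g,d}(E)=[q^d]F_g$.*

*Proof.* At a point of the closed fiber of $\mathcal M_d$ with $c=0$, the map $f$ is inseparable and $\eta$ is exact. So $p\mid d$, and $E$ is supersingular by Proposition 3.2. Under our hypotheses the closed fiber is therefore the Hurwitz stack. Apply Propositions 4.1 and 2.3. ∎

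### 4.2 Counting exact differentials

For the rest of this section $E$ is supersingular. Let $(C,y,f)$ be a point of the closed fiber of $\mathcal L_d$ with $\eta$ exact. Let $S$ be the completed local ring of $\{\mathsf V\eta=0\}\subset\mathcal P_\kappa$ at $(C,y)$. Let $I_f\subset S$ be the ideal where $f$ deforms, and let $K_f\supset I_f$ be the ideal where, in addition, all $f(y_i)$ stay fixed. Put
$$u(f)=\operatorname{length}S/K_f.$$

**Lemma 4.3.** *The ring $S$ is a complete intersection of dimension $3g-4$, and $K_f$ is generated by a system of parameters. Summing over all such points of degree $d$,*
$$\sum\frac{u(f)}{|\mathrm{Aut}|}=-[q^d]F_g^*.$$

*Proof.* Work at any point of the closed fiber of $\mathcal L_d$, exact or not. Put $\nu=\langle\beta,\eta\rangle$, so that $f_*\eta=\nu\,dz$ on $\mathcal L_d$. Over $\mathcal O$ we have $\mathsf Fe_1^{(p)}=\mathrm{Ha}\cdot e_1+\delta\,dz$, where $\delta$ is a unit. Modulo $I^2$,
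$$\epsilon\nu^p=\langle\beta^{(p)},\mathsf V\eta\rangle=\langle\mathsf F\beta^{(p)},\eta\rangle=\mathrm{Ha}\cdot\nu+\delta\langle\alpha,\eta\rangle.$$
So the generator $\langle\alpha,\eta\rangle$ of $I$ may be replaced by
$$\nu\,(\epsilon\nu^{p-1}-\mathrm{Ha}).\tag{4.1}$$
This element vanishes when $j=\epsilon=0$. At an exact point, $K_f$ therefore has $(g-1)+(2g-3)$ generators and finite colength. This proves the first assertion.

Replace (4.1) by either of its two factors. We get finite flat complete intersections over $\mathcal O$, possibly empty, of ranks $r_0$ and $r_1$. Their generic fibers are the parts of $\mathcal L^0_d$ and $\mathcal L_d^1$ that specialize to our point.

Modulo $j$, the second factor is $\epsilon\nu^{p-1}$. Lengths are additive in a one-dimensional Cohen–Macaulay ring, so
$$r_1=u(f)+(p-1)r_0,$$
where we put $u(f)=0$ if $\epsilon$ is a unit. Now sum over all points and apply Proposition 2.3. ∎

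### 4.3 Multiplicities of the inseparable points

A point of $\mathcal M_d$ with $c=0$ has $f=\mathrm{Fr}\circ f'$. Here $(C,y,f')$ is a point of the kind counted in Lemma 4.3, of degree $d/p$, for the supersingular curve $E^{(1/p)}$. This correspondence is a bijection and preserves automorphisms.

**Lemma 4.4.** *Write $f=\mathrm{Fr}^m\circ\pi$ with $\pi$ separable and $m\geq1$. The length of the closed fiber of $\mathcal M_d$ at this point is*
$$p^{3g-4}u(f')+\begin{cases}p^{m(3g-5)},&h(\eta)=0,\\0,&h(\eta)\ne0.\end{cases}$$

*Proof.* Let $M$ be the local ring in question, and regard $h=h(\eta)$ as an element of $S$.

*Step 1: the locus $c=0$.* A deformation of $f$ with zero differential factors through $C^{(p)}$. It is thus the same as a deformation of the Frobenius twist of $f'$. The locus where one exists is defined by $I_{f'}^{[p]}$, or by $K_{f'}^{[p]}$ if we include the point conditions. By Lemma 4.3,
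$$M/(c)=S/K_{f'}^{[p]},\qquad\operatorname{length}M/(c)=p^{3g-4}u(f').\tag{4.2}$$

*Step 2: one equation factors.* With $J$ as in Proposition 4.1, we have $\alpha-c\eta=\mathsf F(\beta^{(p)}-c\chi)$ on the closed fiber. So $J$ is generated by the elements
$$\langle\beta,\xi\rangle^p-c\,\langle\chi,\xi^{(p)}\rangle,\tag{4.3}$$
where $\xi$ runs through a basis of $\mathbb E$. For $\xi=\eta$ this is $\nu^p-ch$.

Modulo $(J,c)$, both $\beta$ and $\eta$ lie in $\operatorname{im}\mathsf F$, so $\nu$ vanishes. Write $\nu\equiv c\nu'$ modulo $J$. We may then take $c\,h'$ as one of the equations, where $h'=h-c^{p-1}\nu'^p$. Therefore
$$\operatorname{length}M=\operatorname{length}M/(c)+\operatorname{length}M/(h').$$
If $h$ is a unit, we are done.

*Step 3: the case where $h$ is not a unit.* Proposition 3.3 applies. Since $a=1$, the kernel of $\mathsf V$ on $\mathbb E$ is spanned by $\eta$ over every quotient of $S$, and the image is the annihilator of $\chi$. In particular $\eta_2$ extends over $\bar S=S/(h)$, and $\langle\chi,\eta_2^{(p)}\rangle$ is a unit there.

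Put $f_n=\mathrm{Fr}^n\circ\pi$. Wherever $f_n$ deforms, $f_n^*dz=c_n\eta$ for a unique $c_n$. So the local ring at $f_n$ of the closed fiber of the corresponding stack $\mathcal M$ is $S/K_{f_n}$. We write $\alpha_n,\beta_n,\nu_n$ for the quantities attached to $f_n$.

For $n=0$, the element $c_0$ is a unit and $c_0\nu_0=\deg\pi=0$, so $\nu_0=0$. By (4.3), $h$ can be taken as one of the $4g-3$ equations of the Hurwitz stack at $\pi$. That stack is étale, so these equations form a regular system of parameters. Hence $\bar S$ is regular of dimension $3g-5$.

We claim that on $\bar S/I_{f_n}$ one has $\nu_n=0$ for $n\ge0$ and $c_n=0$ for $n\ge1$. Assume this for $n$. Work in $\bar S/I_{f_{n+1}}$, and let $I$ be the image of $I_{f_n}$. By Step 1, $(c_{n+1})=I^{[p]}$.

Modulo $I^2$, the class $\beta_{n+1}$ is a constant multiple of $\alpha_n=\mathsf F\beta_n^{(p)}$, and
$$\langle\mathsf F\beta_n^{(p)},\eta_2\rangle=\langle\beta_n,\eta\rangle^p=0.$$
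Thus $\langle\beta_{n+1},\eta_2\rangle\in I^2$. Equation (4.3) with $\xi=\eta_2$ now gives
$$c_{n+1}\in(I^2)^{[p]}=(c_{n+1}^2).$$
So $c_{n+1}=0$, and then $\nu_{n+1}=0$ as in Step 2. This proves the claim.

The claim gives $c\in(h)$ in $M$. Since $p\ge3$, it follows that $(h')=(h)$. Together with (4.2), the claim also gives $K_{f_{n+1}}\bar S=K_{f_n}^{[p]}\bar S$. Since $K_{f_0}\bar S$ is the maximal ideal $\mathfrak m$, we obtain
$$M/(h')=\bar S/\mathfrak m^{[p^m]},$$
which has length $p^{m(3g-5)}$. ∎

**Theorem 4.5.** *For supersingular $E$ one has $N_{g,d}(E)=[q^d]F_g$ if $p\nmid d$, and $N_{g,pn}(E)=T_{g,n}-p^{3g-5}T_{g,n/p}$.*

*Proof.* The first statement is part of Theorem 4.2.

By Proposition 3.3, the inseparable points with $h=0$ are the maps $\mathrm{Fr}^m\circ\pi$ in which $\pi$ is a simply branched cover of degree divisible by $p$. The Frobenius twists of $E$ are conjugate to $E$ under automorphisms of $k$, so they have the same Hurwitz numbers. Equating the degrees of the two fibers of $\mathcal M_{pn}$ and using Lemmas 4.3 and 4.4,
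$$[q^{pn}]F_g=N_{g,pn}(E)-p^{3g-4}[q^n]F_g^*+\sum_{m\ge1,\ p^m\mid n}p^{m(3g-5)}N_{g,pn/p^m}(E).$$
That is, $T_{g,n}=\sum_{m\geq0,\ p^m\mid n}p^{m(3g-5)}N_{g,pn/p^m}(E)$. Subtracting $p^{3g-5}T_{g,n/p}$ leaves the term $m=0$. ∎

## 5 Quasi-modularity of the generating series

We follow the normalizations of [Zho23]. The lattice is $2\pi i(\mathbb Z+\tau\mathbb Z)$, and $q=e^{2\pi i\tau}$, $v_i=e^{z_i}$ and $P_0(e^z)=\wp(z)+2\mathbb G_2$. Matrices act on quasi-modular forms through their almost holomorphic completions. In weight $2n$, the Fricke transform is
$$(F|W)(\tau)=p^n(F|\sigma)(p\tau),\qquad\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

For $\mathbf a=(a_1,a_2)\in(\frac1p\mathbb Z/\mathbb Z)^2$, put $z_{\mathbf a}=2\pi i(a_1\tau+a_2)$ and $\wp_{\mathbf a}(z)=\wp(z+z_{\mathbf a})$. Define the averaged $A$-cycle integral
$$\langle\Psi\rangle=\int_{[0,1]^b}dy\int_{[0,1]^b}dx\ \Psi\big(2\pi i(x+\tau y)\big).$$

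**Theorem 5.1.** *The series $F_g$ is quasi-modular of pure weight $6g-6$ for $\Gamma_0(p)$, and $F_g^*=F_g|W$. The series $T_g$ has level one, and the supersingular generating series is quasi-modular for $\Gamma_0(p^2)$.*

*Proof.* We have $P=\wp-\frac1p\sum_{a_1=0}\wp_{\mathbf a}$. The integrand $\Psi$ of $F_g$ is a polynomial of degree $3g-3$ in the functions $\wp_{\mathbf a}(z_i-z_j)$, and it is symmetric in the $z_i$. So all orderings of the $A$-cycles give the same integral, and $F_g=\langle\Psi\rangle$. The group $\Gamma_0(p)$ preserves the subgroup $\{a_1=0\}$. Lemma A.1 gives the first assertion.

By the same lemma, $F_g|W$ is the averaged integral on the torus of modulus $p\tau$, with $P$ replaced by
$$p\,\wp(z;p\tau)-\sum_{l\bmod p}\wp(z+2\pi il\tau;p\tau)=\sum_{a\in\mathbb F_p^\times}P_a(e^z).$$
This identity follows from the expansion
$$P_a(u)=\sum_{m\in\mathbb Z}\zeta^{am}\frac{q^mu}{(1-q^mu)^2}.$$
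The expansion also gives $P_a(qu)=\zeta^{-a}P_a(u)$ and $P_a(u^{-1})=P_{-a}(u)$.

Expand the product over the edges. Averaging over the substitutions $v_i\mapsto qv_i$ keeps exactly the terms whose labels form a flow. What remains is the integrand of $F_g^*$, which is symmetric and $q$-periodic. Hence $F_g|W=F_g^*$.

Finally, let $U_p$ be the operator $\sum a_nq^n\mapsto\sum a_{pn}q^n$. By the trace formula [Ser73, §3], the series $T_g=F_g|U_p+p^{3g-4}F_g|W$ is $p^{3g-4}$ times the trace of $F_g|W$ to $\mathrm{SL}_2(\mathbb Z)$. Theorem 4.5 gives the expression for the supersingular series in Theorem 1.3, and each of its three terms has level dividing $p^2$. ∎

**Example 5.2.** For $g=2$ only the theta graph occurs. Let $E_2=1-24\sum\sigma_1(d)q^d$ and $\Sigma_l=\sum d\,\sigma_l(d)q^d$. The differential equation of $\wp$ gives $[u^n]P_0^2=\frac{n^2-E_2}{6}\cdot\frac{n}{1-q^n}$ for $n\ne0$. From this one finds $F_2^{\mathbb C}=\frac1{18}(\Sigma_3-E_2\Sigma_1)$ and
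$$F_2(q)=F_2^{\mathbb C}(q)+2p^3F_2^{\mathbb C}(q^p)-\frac{p^4}6\Sigma_3(q^p)+\frac{p^2}6E_2(q)\Sigma_1(q^p),\qquad T_2=\frac{p(p^2-1)(p-2)}6\,\Sigma_3.$$
So for supersingular $E$ and $p\mid d$,
$$N_{2,d}(E)=\frac{(p^2-1)(p-2)}{6}\,d\,\big(\sigma_3(d/p)-\sigma_3(d/p^2)\big),$$
where $\sigma_3$ vanishes on non-integers. For $p=3$ the first values are as follows.

| $d$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|
| characteristic zero | 2 | 16 | 60 | 160 | 360 | 672 | 1240 | 1920 |
| ordinary | 2 | 4 | 24 | 52 | 90 | 204 | 376 | 372 |
| supersingular | 2 | 4 | 24 | 52 | 72 | 204 | 376 | 324 |

### Further questions

Two cases lie outside this paper. In characteristic $2$ all double points are wild, so the counting problem itself changes. For higher ramification the last step of Lemma 2.2 fails, because a component of positive genus can carry an exact form with a single zero. It would be interesting to know whether the full $n$-point function of [BO00, Zho23] nevertheless has an enumerative counterpart in characteristic $p$.

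## Appendix A. Averaged $A$-cycle integrals with level structure

**Lemma A.1.** *Let $\Psi$ be a homogeneous polynomial of degree $n$, with constant coefficients, in the functions $\wp_{\mathbf a}(z_i-z_j)$ with $i\neq j$. Then $\langle\Psi\rangle$ is quasi-modular of pure weight $2n$ for $\Gamma(p)$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$ one has $\langle\Psi\rangle|\gamma=\langle\Psi^\gamma\rangle$, where $\Psi^\gamma$ is obtained by replacing each label $\mathbf a$ with $\mathbf a\gamma$.*

*Proof.* Let $Z=\theta'/\theta$, where $\theta$ is the odd Jacobi theta function. Then $Z'=-\wp-2\mathbb G_2$ and $Z(z+2\pi i\tau)=Z(z)-1$. Put $Z_{\mathbf a}(z)=Z(z+z_{\mathbf a})+a_1$. The coefficient $G_{l,\mathbf a}$ of $z^{l-1}$ in $Z_{\mathbf a}$ is a classical Eisenstein series of weight $l$ and level $p$, and $G_{l,\mathbf a}|\gamma=G_{l,\mathbf a\gamma}$.

Treat the $z_i$ and the real numbers $y_i$ as separate variables. We prove the lemma for all homogeneous polynomials $\Psi$ in the following symbols:

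- $\mathsf Z^{ij}_{\mathbf a}=Z_{\mathbf a}(z_i-z_j)+y_i-y_j$, of weight $1$;
- $Z_{\mathbf a}^{(l)}(z_i-z_j)$ for $l\ge1$, of weight $l+1$;
- $G_{l,\mathbf a}$, of weight $l$.

All of them are invariant under $z_i\mapsto z_i+2\pi i$ and under $(z_i,y_i)\mapsto(z_i+2\pi i\tau,y_i+1)$. Put
$$\Phi=\sum_{l\ge0}(-1)^l\frac{(\mathsf Z_{\mathbf 0}^{12})^{l+1}}{(l+1)!}\,\partial_{y_1}^l\Psi .$$
The sum is finite, and $\partial_{y_1}\Phi=\Psi$.

Fix the other variables generically. The integral of $\Phi$ over the $A$-cycle in $z_1$ at height $y_1$ is a periodic, piecewise polynomial function of $y_1$. Its derivative is the corresponding integral of $\Psi$, and its jumps are residues. So, with a universal sign,
$$\int_0^1dy_1\int_0^1dx_1\,\Psi=\pm\sum_{j\ne1}\sum_{\mathbf a}\operatorname{Res}_{\varepsilon=0}\Phi\Big|_{z_1=z_j-z_{\mathbf a}+\varepsilon,\ y_1=y_j-a_1}.$$

Under this substitution, $\mathsf Z^{1i}_{\mathbf a'}$ becomes the Taylor expansion of $\mathsf Z^{ji}_{\mathbf a'-\mathbf a}$ if $i\ne j$, and the Laurent series $Z_{\mathbf a'-\mathbf a}(\varepsilon)$ if $i=j$. The right-hand side is therefore a polynomial of the same kind and the same weight as $\Psi$, in one variable fewer.

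Iterating expresses $\langle\Psi\rangle$ as a homogeneous polynomial in the $G_{l,\mathbf a}$. The procedure uses only the group structure of the labels, so it commutes with $\mathbf a\mapsto\mathbf a\gamma$. ∎
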